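\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{nonsec}[equation]{}

\newcommand{\R}{\mathbb R}
\newcommand{\Bbn}{\overline{B}^n}
\newcommand{\cH}{\mathcal H}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname*{osc}}

\begin{document}

\title[Equilibrium measures and Hausdorff dimension]
{Conformal Capacity, Equilibrium Measures, and the Jones--Wolff Theorem in Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Condenser capacity, $p$-harmonic measure, Hausdorff dimension,
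obstacle problem, uniformly perfect set.}
\subjclass[2020]{Primary 31C45; Secondary 28A78, 30C85, 35J92}

\begin{abstract}
Using an obstacle problem defined in terms of the distance function, we prove that the
conformal equilibrium measure of every compact set in $\R^n$ is concentrated on a set of
$\sigma$-finite $(n-1)$-dimensional Hausdorff measure. This extends the planar theorems
of Jones and Wolff to all dimensions. It also settles a conjecture of Akman, Lewis, and
Vogel, who proved the result for uniformly perfect sets. Moreover, we show that for
$2\le p<n$ the corresponding $p$-harmonic measures have Hausdorff dimension at most
$n-1+C(n)(n-p)$.
\end{abstract}

\maketitle

\section{Introduction}

The metric size of the sets that carry harmonic measure is a central topic of geometric
function theory. In the plane, Makarov \cite{Mak} proved that the harmonic measure of a
simply connected domain has dimension one. For arbitrary plane domains, Jones and Wolff
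\cite{JW} proved that the dimension is at most one, and Wolff \cite{W1} proved that the
measure is concentrated on a set of $\sigma$-finite length. For the Laplace equation in
$\R^n$, $n\ge3$, the dimension stays away from $n$ \cite{Bo,ABG}, but it can exceed
$n-1$ \cite{W2}. The conformally invariant equation in $\R^n$ is, however, the
$n$-Laplace equation. Our goal is to show that for this equation the planar theorem
holds in all dimensions, with no assumption on the boundary.

Let $G\subset\R^n$, $n\ge2$, be a bounded domain and let $E\subset G$ be compact. The
\emph{conformal capacity} $\capa(G,E)$ of the condenser $(G,E)$ is the infimum of
$\int|\nabla\eta|^n\,dx$ over all $\eta\in C_0^\infty(G)$ with $\eta\ge1$ on $E$.
Minimizing sequences converge in $W^{1,n}_0(G)$ to the potential $P$ of the condenser.
The \emph{equilibrium measure} $-\dv(|\nabla P|^{n-2}\nabla P)$ is a positive measure on
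$E$ of total mass $\capa(G,E)$. We write $\cH^s$ for the $s$-dimensional Hausdorff
measure.

\begin{theorem}\label{thmCond}
The equilibrium measure of every condenser $(G,E)$ in $\R^n$ is concentrated on a set of
$\sigma$-finite $\cH^{n-1}$ measure. In particular, it is singular with respect to
$\cH^s$ for every $s>n-1$.
\end{theorem}

The case of two concentric balls shows that the number $n-1$ is sharp. Theorem
\ref{thmCond} follows from a local result for a larger class of equations. Let $p\ge2$
and $\Lambda\ge1$. Let $\Phi\in C^2(\R^n\setminus\{0\})$ be positively homogeneous of
degree $p$, with $\Phi(0)=0$ and
\begin{equation}\label{ell}
\Lambda^{-1}|\xi|^{p-2}I\le D^2\Phi(\xi)\le\Lambda|\xi|^{p-2}I,\quad \xi\ne0,
\end{equation}
and put $A=\nabla\Phi$. The choice $\Phi(\xi)=|\xi|^p/p$, $\Lambda=p-1$, gives the
$p$-Laplace equation. A function $u\in W^{1,p}_{\rm loc}(G)$ is a \emph{subsolution} if
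the distribution $\mu_u=\dv A(\nabla u)$ is a positive measure, called the
\emph{Riesz measure} of $u$, and a \emph{solution} if $\mu_u=0$. A nonnegative
subsolution is locally bounded, and we define it at every point by
\begin{equation}\label{rep}
u(x)=\lim_{r\to0}\operatorname*{ess\,sup}_{B^n(x,r)}u .
\end{equation}
Its zero set is denoted by $Z(u)$.

\begin{theorem}\label{thmMain}
Let $p\ge n$ and let $u$ be a nonnegative subsolution in a domain $G\subset\R^n$. Then
\[
\limsup_{r\to0}\frac{\mu_u(B^n(x,r))}{r^{n-1}}>0
\quad\text{for $\mu_u$-almost every } x\in Z(u).
\]
Consequently, the restriction of $\mu_u$ to $Z(u)$ is concentrated on a set of
$\sigma$-finite $\cH^{n-1}$ measure.
\end{theorem}

The basic example is the following. Let $O$ be open, let $B$ be a ball centered on
$\partial O$, and let $u$ be a positive $p$-harmonic function in $O\cap B$ which vanishes
continuously on $\partial O\cap B$. Extended by zero, $u$ is a subsolution in $B$. Its
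Riesz measure lies on $\partial O\cap B\subset Z(u)$ and is called the
\emph{$p$-harmonic measure} associated with $u$.

The dimension of this measure was first studied by Bennewitz and Lewis \cite{BL} in the
plane. For $p\ge n$, Lewis, Nystr\"om, and Vogel \cite{LNV} proved the
$\sigma$-finiteness for sufficiently flat Reifenberg domains. The strongest earlier
results known to us are due to Akman, Lewis, and Vogel; see \cite{ALV1} for the
$p$-Laplace equation and \cite[Thm 1.11]{ALV2} for general $\Phi$. They cover all open
sets when $p>n$, but for $p=n$ they require that the boundary be locally uniformly fat
with respect to the conformal capacity. This capacity condition is equivalent to uniform
perfectness \cite[Thm 4.1]{JV}, \cite[Section 6]{RSV}. It was conjectured in
\cite{ALV1} that the condition can be dropped, and Theorem \ref{thmMain} proves this
conjecture. Our proof uses neither these theorems nor their planar predecessors.

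The method also applies below the conformal exponent.

\begin{theorem}\label{thmBelow}
There is a constant $C_*=C_*(n,\Lambda)$ such that, for $2\le p<n$ and every nonnegative
subsolution $u$, the restriction of $\mu_u$ to $Z(u)$ is concentrated on a set of
Hausdorff dimension at most
\[
n-1+C_*(n-p).
\]
\end{theorem}

This bound is informative when $p$ is close to $n$. A second conjecture of \cite{ALV1}
predicts that the bound $n-1$ itself holds for $p$-harmonic measures when $n\ge3$ and
$n-p$ is small. We do not prove that conjecture.

All three theorems are derived from one estimate, in which $t^+=\max\{t,0\}$.

\begin{theorem}\label{thmDens}
Let $p\ge2$, let $u$ be a nonnegative subsolution in $G$, and let
$\Bbn(x_0,17r)\subset G$. For $\lambda>0$, let $E_\lambda$ be the set of points
$x\in Z(u)\cap B^n(x_0,r)$ such that
\[
\sup_{0<s\le16r}\frac{\mu_u(B^n(x,s))}{s^{n-1}}\le\lambda
\quad\text{and}\quad
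\lim_{s\to0}\frac{\mu_u(B^n(x,s))}{s^{n-1}}=0 .
\]
Then $\mu_u(E_\lambda)\le C(n-p)^+\lambda r^{n-1}$, where $C$ depends only on $n$,
$\Lambda$, and an upper bound for $p$.
\end{theorem}

Rainio, Sugawa, and Vuorinen \cite[Thms 1.3, 1.4]{RSV} showed that
uniform perfectness can be tested from the inside, at each point $z$ of the domain, on
the scale of the distance $d(z)$ from $z$ to the boundary. We use a pointwise test of
this kind, the inequality $v(z)\le d(z)|\nabla v(z)|$. Its relation to their capacity
test function is explained in \ref{testFun}. Like the earlier proofs
\cite{Ca,JW,W1,ALV1}, ours estimates the integral of the logarithm of the gradient with
respect to the Riesz measure. We show that this estimate holds for a subsolution $v$ if
the test is satisfied on the support of $\mu_v$. We then replace $u$ by the largest
subsolution below a convex function of the distance. The Riesz measure of the new
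function lies on the contact set, where the test holds by convexity, however thin the
boundary may be.

\section{Preliminary results}

This section collects the facts about subsolutions and Hausdorff measures that are needed
later. We write $B^n(x,r)$ and $\Bbn(x,r)$ for open and closed balls, $d(x,F)$ for the
distance from $x$ to $F$, and $|F|$ for the Lebesgue measure of $F$. The letter $C$
denotes positive constants which depend only on $n$, $\Lambda$, and an upper bound for
$p$.

\begin{nonsec}{\bf Structure of the equation.}
By homogeneity,
\begin{equation}\label{euler}
\langle A(\xi),\xi\rangle=p\Phi(\xi),\qquad D^2\Phi(\xi)\xi=(p-1)A(\xi).
\end{equation}
Hence \eqref{ell} gives $|\xi|^p/C\le\Phi(\xi)\le\Lambda|\xi|^p$. Integrating
\eqref{ell} along segments, we also obtain
\begin{equation}\label{mono}
\begin{aligned}
\langle A(\xi)-A(\xi'),\xi-\xi'\rangle&\ge|\xi-\xi'|^p/C,\\
|A(\xi)-A(\xi')|&\le C(|\xi|+|\xi'|)^{p-2}|\xi-\xi'| .
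\end{aligned}
\end{equation}
If $u$ is a subsolution in $G$, $B$ is a ball with $\overline B\subset G$, and
$\zeta\in W_0^{1,p}(B)$ satisfies $0\le\zeta\le t$, then approximation by smooth
functions shows that
\begin{equation}\label{test}
0\le-\int\langle A(\nabla u),\nabla\zeta\rangle\,dx\le t\,\mu_u(B).
\end{equation}
For $c,R>0$, the function $\tilde u(y)=u(x+Ry)/(cR)$ is a subsolution with
\begin{equation}\label{scale}
\mu_{\tilde u}(F)=c^{1-p}R^{1-n}\mu_u(x+RF).
\end{equation}
\end{nonsec}

\begin{lemma}\label{lemMax}
Convex functions are subsolutions, and so is the maximum of two subsolutions.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{ell} for smooth convex functions, and then by
mollification. Let $u_1,u_2$ be subsolutions, let $\eta\ge0$ be a test function, and put
$\theta=\min\{1,(u_1-u_2)^+/\varepsilon\}$. Test the two inequalities with $\theta\eta$
and $(1-\theta)\eta$ and add them. The sum of the terms containing $\nabla\theta$ is
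nonnegative by \eqref{mono}, and so
\[
\int\langle\theta A(\nabla u_1)+(1-\theta)A(\nabla u_2),\nabla\eta\rangle\,dx\le0 .
\]
Now let $\varepsilon\to0$.
\end{proof}

The next estimates are classical. They are obtained by Moser's iteration from the Sobolev
inequality
\begin{equation}\label{sob}
\Big(\frac1{|B|}\int_B|\zeta|^{pn/(n-1)}dx\Big)^{(n-1)/n}
\le Cr^{p-n}\int_B|\nabla\zeta|^p\,dx,\quad \zeta\in W^{1,p}_0(B),
\end{equation}
where $B$ is a ball of radius $r$, and their constants are uniform for $p$ in bounded
subsets of $[2,\infty)$.

\begin{lemma}[{\cite{Se}, \cite[Thms 3.34, 6.2, 6.6]{HKM}}]\label{lemInt}
Let $H$ be a solution in $B=B^n(x,r)$ and let $B'=\Bbn(x,r/2)$. Then $H$ is continuous
and
\begin{enumerate}
\item $\sup_{B'}|H|\le C|B|^{-1}\int_B|H|\,dx$,
\item $\osc_{B^n(x,\sigma r)}H\le C\sigma^\alpha\osc_{B'}H$ for $0<\sigma\le1/2$,
\item $\sup_{B'}H\le CH(x)$ if $H\ge0$.
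\end{enumerate}
Here $\alpha>0$ depends on the same data as $C$.
\end{lemma}

The following regularity result will be used only qualitatively.

\begin{lemma}\label{lemReg}
Let $v\in W^{1,p}(D)$ be bounded and let $\dv A(\nabla v)=f\in L^\infty(D)$. Then
$v\in C^1(D)$, and $v\in W^{2,2}_{\rm loc}$ in the open set $\{\nabla v\ne0\}$.
\end{lemma}

\begin{proof}
The first claim is contained in \cite[Thm 1]{To}. Near a point where $\nabla v\ne0$, the
difference quotients of $v$ therefore satisfy uniformly elliptic linear equations. The
right-hand sides are the difference quotients of $f$, which are bounded in $W^{-1,2}$.
The Caccioppoli inequality gives the second claim.
\end{proof}

\begin{lemma}[{\cite[Thm 6.9]{Mat}}]\label{lemCover}
Let $\mu$ be a Radon measure in $G$ and let $s>0$. The set of points $x\in G$ with
$\limsup_{r\to0}r^{-s}\mu(B^n(x,r))>0$ has $\sigma$-finite $\cH^s$ measure.
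\end{lemma}

\begin{nonsec}{\bf Capacity test function.}\label{testFun}
This paragraph relates our pointwise test to uniform perfectness and is not needed in
the proofs. Let $d(z)=d(z,\partial G)$ and consider the capacity test function
$c_G(z)=\capa(G,\Bbn(z,d(z)/2))$ of \cite{RSV}. A positive $n$-harmonic function $H$ in
$G$ satisfies $\int|\eta\nabla\log H|^n\,dx\le C\int|\nabla\eta|^n\,dx$ for
$\eta\in C^\infty_0(G)$. Together with the Harnack inequality and the interior gradient
estimate, this gives
\[
\frac{d(z)|\nabla H(z)|}{H(z)}\le C\,c_G(z)^{1/n}.
\]
By \cite[Thm 1.3]{RSV}, the function $c_G$ is bounded away from zero exactly when
$\partial G$ is uniformly perfect. For any other boundary, the ratio on the left becomes
arbitrarily small on some Whitney balls. The reciprocal of this ratio, for a modified
function, is what controls the error term in Lemma \ref{lemDiv} below.
\end{nonsec}

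\section{Harnack inequality and growth near a zero}

Here we show that a growth bound for the Riesz measure on the balls centered at a zero of
$u$ gives a linear bound for $u$. The result belongs to the circle of potential estimates
of Kilpel\"ainen and Mal\'y \cite{KM}. Since the dependence of the constant on $p$
matters, we give a direct proof by the comparison method described in \cite{KuM}.

\begin{lemma}\label{lemGrowth}
Let $u$ be a nonnegative subsolution in $G$, let $\Bbn(x,r)\subset G$, and let $u(x)=0$.
If $\lambda>0$ and $\mu_u(B^n(x,s))\le\lambda s^{n-1}$ for $0<s\le r$, then
\[
u(y)\le C_0\lambda^{1/(p-1)}|y-x|,\quad |y-x|\le r/2,
\]
where $C_0$ depends on the same data as $C$.
\end{lemma}

\begin{proof}
We may assume that $r=2|y-x|$ and, by \eqref{scale}, that $x=0$ and $r=\lambda=1$. Let
$\sigma\in(0,1/2)$, $r_k=\sigma^k$, $B_k=B^n(0,r_k)$, and $B_k'=\Bbn(0,r_k/2)$ for
$k\ge0$. Let $H_k$ be the solution in $B_k$ with $H_k-u\in W_0^{1,p}(B_k)$. By the
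comparison principle, $0\le u\le H_k\le\sup_{B_k}u$ in $B_k$. In particular,
$H_k(0)\to0$ by \eqref{rep}.

For $t>0$ put $\zeta=\min\{H_k-u,t\}$. By \eqref{mono} and \eqref{test},
\[
\int_{B_k}|\nabla\zeta|^p\,dx
\le C\int_{B_k}\langle A(\nabla H_k)-A(\nabla u),\nabla\zeta\rangle\,dx
\le Ct\,r_k^{n-1}.
\]
For $t\ge r_k$, the inequality \eqref{sob} now gives
\[
\frac{|\{H_k-u\ge t\}|}{|B_k|}\le C(r_k/t)^{(p-1)n/(n-1)}\le C(r_k/t)^{n/(n-1)} .
\]
Integrating in $t$, we see that the mean of $H_k-u$ over $B_k$ is at most $Cr_k$.

Let $o_k=\osc_{B_k'}H_k$ and $d_k=\sup_{B'_{k+1}}|H_{k+1}-H_k(0)|$, so that
$o_{k+1}\le2d_k$. In $B_{k+1}$ we have
\[
|H_{k+1}-H_k(0)|\le(H_{k+1}-u)+(H_k-u)+|H_k-H_k(0)| .
\]
Hence Lemma \ref{lemInt}(1),(2) gives
\[
d_k\le\theta o_k+C\sigma^{-n}r_k,\qquad\theta=C\sigma^\alpha .
\]
By Lemma \ref{lemInt}(3), $o_0\le CH_0(0)$. We can therefore fix $\sigma$, depending only
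on the data, so that $\theta\le1/4$ and $\theta o_0\le H_0(0)/4$. For every $m$ we then
have
\[
\sum_{k=0}^md_k\le\frac14H_0(0)+\frac12\sum_{k=0}^md_k+C .
\]
Since $|H_{k+1}(0)-H_k(0)|\le d_k$ and $H_k(0)\to0$, it follows that
$H_0(0)\le\sum_kd_k\le H_0(0)/2+C$. Thus $H_0(0)\le C$, and $u(y)\le H_0(y)\le C$ by
Lemma \ref{lemInt}(3).
\end{proof}

\section{Divergence inequality}

If $v$ is a solution and $p\ge n$, then $\log\Phi(\nabla v)$ is a subsolution of the
linearized equation. This is the key observation of \cite{BL,LNV,ALV2}. We need a version
for functions $v$ that are only subsolutions, with an error term proportional to the
Riesz measure. Related divergence identities are used in \cite{AFM,CM}. For $p<n$ the
logarithm has to be replaced by a power, which for harmonic functions is the power of
Stein and Weiss \cite{SW}.

\begin{nonsec}{\bf Truncated logarithm.}\label{trunc}
Fix $\tau\in(0,1)$ and a number $\kappa$ with
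\begin{equation}\label{kappa}
0<\kappa\le1,\qquad\kappa\ge\frac{n-p}{p(n-1)} .
\end{equation}
Choose a smooth nondecreasing function $\chi:[0,\infty)\to[0,1]$ which vanishes near $0$,
equals $1$ on $[\tau,\infty)$, and satisfies $t\chi'(t)\le1$. Put
\[
\gamma(t)=t^\kappa\chi(t),\qquad \ell(t)=\int_1^t\gamma(s)\,\frac{ds}s .
\]
Then
\begin{equation}\label{gam}
0\le\gamma(t)\le1+t,\qquad\kappa\gamma(t)\le t\gamma'(t)\le2(1+t).
\end{equation}
The function $\ell$ is nondecreasing and constant near $0$, and
\begin{equation}\label{ellBd}
\ell(t)\le t,\qquad|\ell(t)|\le(1+t)|\log t|,\qquad
\ell(\tau)=-\frac{1-\tau^\kappa}\kappa .
\end{equation}
\end{nonsec}

\begin{nonsec}{\bf The vector field.}\label{field}
Let $v$ and $f$ be as in Lemma \ref{lemReg}, and write $V=A(\nabla v)$ and
$\varphi=\Phi(\nabla v)$. Almost everywhere in $\Omega=\{\nabla v\ne0\}$ we define
\[
W=fV-(DV)V,\qquad
Q=\frac{v}{|\nabla v|^2}\max_{|y|=1,\ y\perp\nabla v}\langle D^2v\,y,y\rangle^+ ,
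\]
where $(DV)_{ij}=\partial_jV_i$. Outside $\Omega$ we put $Q=0$. Thus $Q$ is
$v/|\nabla v|$ times the positive part of the largest principal curvature of the level
surface. Finally, let
\[
X=(p-1)\ell(\varphi)V+v\,\frac{\gamma(\varphi)}{\varphi}\,W ,
\]
where the second term is taken to be zero outside $\Omega$.
\end{nonsec}

\begin{lemma}\label{lemDiv}
Suppose that $v\ge0$ and $f\ge0$. Then $X\in L^2_{\rm loc}(D)$, its distributional
divergence belongs to $L^1_{\rm loc}(D)$, and almost everywhere
\[
\dv X\le f\,\big[(p-1)\ell(\varphi)+C(1+\varphi)(1+Q)\big].
\]
The constant $C$ does not depend on $\tau$ or $\kappa$.
\end{lemma}

\begin{proof}
Since $\varphi$ is continuous, $X=(p-1)\ell(0)V$ in a neighborhood of $D\setminus\Omega$,
and there the claim is clear. It remains to work in $\Omega$, where $V$ and $\varphi$ are
continuous and belong to $W^{1,2}_{\rm loc}$. The identity
\begin{equation}\label{divW}
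\dv W=(\tr DV)^2-\tr\big((DV)^2\big)
\end{equation}
holds for every smooth field $V$ with $f=\dv V$, and it extends to our field by
mollification. Thus $W\in L^2_{\rm loc}$ and $\dv W\in L^1_{\rm loc}$. By another
mollification, the product rule applies to $W$ multiplied by any continuous
$W^{1,2}_{\rm loc}$ function. The rest of the proof is a pointwise computation.

Put
\[
S=D^2\Phi(\nabla v)^{1/2},\qquad N=S\,D^2v\,S,\qquad
e=\frac{S\nabla v}{|S\nabla v|},\qquad p'=\frac p{p-1}.
\]
The matrix $DV=S^2D^2v$ is similar to the symmetric matrix $N$. In an orthonormal basis
$e,e_2,\dots,e_n$, write
\[
N=\begin{pmatrix}a&b^{t}\\ b&T\end{pmatrix},\qquad h=\tr T,\qquad q=ah-|b|^2 .
\]
Then $f=a+h$, and consequently
\begin{equation}\label{qT}
q\le fh-h^2,\qquad\tr(T^2)\ge\frac{h^2}{n-1},
\end{equation}
the second inequality being the Cauchy--Schwarz inequality. By \eqref{euler},
$|S\nabla v|^2=p(p-1)\varphi$ and $V=|S\nabla v|\,Se/(p-1)$. Since
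$\nabla\varphi=D^2v\,V$, we find
\begin{gather*}
\langle V,\nabla v\rangle=p\varphi,\qquad
\langle(DV)V,\nabla v\rangle=p\varphi a,\\
\langle V,\nabla\varphi\rangle=p'\varphi a,\qquad
\langle(DV)V,\nabla\varphi\rangle=p'\varphi(a^2+|b|^2).
\end{gather*}
These identities and \eqref{divW} give
\[
\langle W,\nabla v\rangle=p\varphi h,\qquad
\langle W,\nabla\varphi\rangle=p'\varphi q,\qquad
\dv W=2q+h^2-\tr(T^2).
\]

Write $\gamma=\gamma(\varphi)$ and $\omega=(2-p')\gamma+p'\varphi\gamma'(\varphi)$. Since
$p'\le2$, it follows from \eqref{gam} that
\[
0\le(2-p'+p'\kappa)\gamma\le\omega\le C(1+\varphi).
\]
The product rule now yields
\begin{align*}
\dv\big((p-1)\ell(\varphi)V\big)&=(p-1)\ell(\varphi)f+p\gamma a,\\
\dv\Big(\frac{v\gamma}{\varphi}W\Big)
&=p\gamma h+\frac v\varphi\Big[\omega q+\gamma\big(h^2-\tr(T^2)\big)\Big].
\end{align*}
By \eqref{qT}, the expression in square brackets is at most
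\[
\omega fh+h^2\Big(\gamma-\frac\gamma{n-1}-\omega\Big)
\le\omega fh+\gamma h^2\Big(\frac1{p-1}-\frac1{n-1}-p'\kappa\Big)\le\omega fh,
\]
where the last step is \eqref{kappa}. Therefore
\[
\dv X\le f\Big[(p-1)\ell(\varphi)+p\gamma+\omega\,\frac{vh}\varphi\Big].
\]
Finally, $h=\sum_{i\ge2}\langle D^2v\,Se_i,Se_i\rangle$. Each vector $Se_i$ is orthogonal
to $\nabla v$ and satisfies $|Se_i|^2\le\Lambda|\nabla v|^{p-2}$. Hence
$vh/\varphi\le CQ$, and the lemma follows.
\end{proof}

\section{Obstacle problem and the distance function}\label{secObs}

In this section we construct subsolutions for which the quantity $Q$ is bounded on the
support of the Riesz measure. Lemma \ref{lemDiv} then shows that little mass can lie
where the slope of the obstacle is small.

\begin{nonsec}{\bf The obstacle.}\label{obst}
Let $D=B^n(0,6)$, $\psi_0(x)=|x|^2+5$, and
\[
w(x)=\begin{cases}10(|x|-2)^+,&|x|\le5,\\ \psi_0(x),&|x|\ge5.\end{cases}
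\]
The function $w$ is convex, and $0\le w\le\psi_0\le41$ in $D$. Let
$x_1=0,x_2,\dots,x_m$ be points of $\Bbn(0,1)$. Let $\Psi:\R\to[0,\infty)$ be a smooth
convex function which vanishes on $(-\infty,\sigma]$ for some $\sigma>0$ and satisfies
\[
\Psi(1)\ge41,\qquad\Psi'\le100 .
\]
Define
\[
\psi_j(x)=\Psi(|x-x_j|),\quad1\le j\le m,\qquad\psi=\min_{0\le j\le m}\psi_j .
\]
Each $\psi_j$ is smooth. We have $w\le\psi$ in $D$, because $w=0$ for $|x|\le2$, while
$\psi_j\ge41$ for $|x|\ge2$ and $j\ge1$.

Let $v$ minimize $\int_D\Phi(\nabla v)\,dx$ in the class
\[
\mathcal K=\{g\in w+W^{1,p}_0(D):g\le\psi\}.
\]
Since $w\in\mathcal K$, the minimizer exists and $\|\nabla v\|_{L^p(D)}\le C$. It
satisfies
\begin{equation}\label{VI}
\int_D\langle A(\nabla v),\nabla(g-v)\rangle\,dx\ge0,\quad g\in\mathcal K .
\end{equation}
The constants $C$ below do not depend on $\Psi$, $m$, or the points $x_j$.
\end{nonsec}

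The next lemma lists standard properties of $v$. Its second part is a form of the
Lewy--Stampacchia inequality \cite{LS}, and we include the usual argument.

\begin{lemma}\label{lemObs}
{\rm(1)} Every subsolution $g\in\mathcal K$ satisfies $g\le v$. In particular,
$0\le w\le v\le\psi$, and $v=\psi_0$ for $5\le|x|<6$.

{\rm(2)} The distribution $f=\dv A(\nabla v)$ is a nonnegative bounded function. It
vanishes almost everywhere in $\{v<\psi\}$, and $\int_Df\,dx\le C$.
\end{lemma}

\begin{proof}
(1) Apply \eqref{VI} to $\max\{g,v\}$ and test the inequality for $g$ with $(g-v)^+$.
This gives
\[
\int_D\langle A(\nabla g)-A(\nabla v),\nabla(g-v)^+\rangle\,dx\le0,
\]
so $g\le v$ by \eqref{mono}. By Lemma \ref{lemMax}, we may take $g=w$.

(2) Taking $g=v-\eta$ with $\eta\ge0$ in \eqref{VI}, we see that $f\ge0$. Since $A$ is
locally Lipschitz, there is a number $L>0$ with $\dv A(\nabla\psi_j)\le L$ in $D$ for all
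$j$. Let $\tilde v$ minimize $\int_D(\Phi(\nabla g)+Lg)\,dx$ among all
$g\in w+W_0^{1,p}(D)$ with $g\ge v$. For every such $g$,
\begin{equation}\label{VI2}
\int_D\big(\langle A(\nabla\tilde v),\nabla(\tilde v-g)\rangle+L(\tilde v-g)\big)\,dx\le0 .
\end{equation}
In particular, $\dv A(\nabla\tilde v)\le L$. The choice $g=\min\{\tilde v,\psi_j\}$ and
the definition of $L$ give
\[
\int_D\langle A(\nabla\tilde v)-A(\nabla\psi_j),\nabla(\tilde v-\psi_j)^+\rangle\,dx\le0 .
\]
Thus $\tilde v\le\psi_j$ for all $j$, that is, $\tilde v\in\mathcal K$. Now use
\eqref{VI} with $g=\tilde v$ and \eqref{VI2} with $g=v$. Since $\tilde v\ge v$, we obtain
$\int_D\langle A(\nabla\tilde v)-A(\nabla v),\nabla(\tilde v-v)\rangle\,dx\le0$. Hence
$\tilde v=v$ and $0\le f\le L$.

By Lemma \ref{lemReg}, the set $\{v<\psi\}$ is open. Variations of both signs are
admissible there, so $f=0$ in this set. For the last claim, fix
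$\eta\in C_0^\infty(D)$ with $0\le\eta\le1$ and $\eta=1$ on $\Bbn(0,5)$. By (1),
\[
\int_Df\,dx=\int_D\big((1-\eta)\dv A(\nabla\psi_0)
-\langle A(\nabla\psi_0),\nabla\eta\rangle\big)\,dx\le C .\qedhere
\]
\end{proof}

The following lemma is the main step of the paper.

\begin{lemma}\label{lemMass}
Let $\kappa$ satisfy \eqref{kappa}, and let $\delta>0$ be so small that
$\tau=\Lambda\delta^p<1$. If $0<\rho\le1$ and $\Psi'(\rho)\le\delta$, then
\[
\int_Uf\,dx\le\frac{C\kappa}{1-\tau^\kappa},\qquad U=\bigcup_{j=1}^mB^n(x_j,\rho).
\]
\end{lemma}

\begin{proof}
We use the notation of \ref{trunc} and \ref{field}. By Lemma \ref{lemObs}, $f$ vanishes
almost everywhere outside the contact sets $K_j=\{v=\psi_j\}$, $0\le j\le m$. The
function $\psi_j-v$ is nonnegative and of class $C^1$, so $\nabla v=\nabla\psi_j$ on
$K_j$. It follows that $\varphi\le C$ on $K_j$ and, by Lemma \ref{lemReg}, that
$D^2v=D^2\psi_j$ almost everywhere on $K_j\cap\Omega$.

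Let $r$ be the distance from $x\in K_j\cap\Omega$ to the center of the radial function
$\psi_j$. On the orthogonal complement of $\nabla\psi_j$, the Hessian of $\psi_j$ is
$|\nabla\psi_j|/r$ times the identity. Hence
\[
Q=\frac{v}{r|\nabla v|}\quad\text{almost everywhere on }K_j\cap\Omega .
\]
For $j\ge1$, convexity gives $v=\Psi(r)\le r\Psi'(r)=r|\nabla v|$, and so $Q\le1$. For
$j=0$ we have $5\le v\le\psi_1\le100r$, and so $Q=(r^2+5)/(2r^2)\le C$. Lemma
\ref{lemDiv} therefore yields
\begin{equation}\label{divX}
\dv X\le f\,[(p-1)\ell(\varphi)+C]\quad\text{almost everywhere in }D .
\end{equation}

By \eqref{ellBd}, $\ell(\varphi)\le C$ at all contact points. Suppose that $x\in U$ is a
contact point, and let $x_j$ be a point of $\{x_1,\dots,x_m\}$ nearest to $x$. Then
$\psi_j(x)\le\delta\rho<\psi_0(x)$, so that $\psi(x)=\psi_j(x)$ and $x\in K_j$. Thus
$|\nabla v(x)|\le\delta$, $\varphi(x)\le\tau$, and $\ell(\varphi(x))\le\ell(\tau)$.

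In the ring $5<|x|<6$ we have $v=\psi_0$, and hence $|X|\le C$ there by \eqref{gam} and
\eqref{ellBd}. Multiply \eqref{divX} by the function $\eta$ from the preceding proof and
integrate. Since $\eta=1$ on $U$ and $\int_Df\,dx\le C$, we obtain
\[
-C\le-\int_D\langle X,\nabla\eta\rangle\,dx=\int_D\eta\dv X\,dx
\le(p-1)\ell(\tau)\int_Uf\,dx+C .
\]
The claim follows from the value of $\ell(\tau)$ in \eqref{ellBd}.
\end{proof}

\section{Proof of Theorems \ref{thmCond}, \ref{thmMain}, and \ref{thmDens}}

We now transfer the estimate of Lemma \ref{lemMass} from $v$ to a given subsolution $u$.
For this purpose we use the function $\max\{u+t,v\}$ with small $t>0$, a device familiar
from the comparison of Monge--Amp\`ere measures in pluripotential theory.

\begin{proposition}\label{propFlat}
Let $F\subset\Bbn(0,1)$ be a compact set containing $0$. Let $u$ be a subsolution in
$B^n(0,3)$ such that $0\le u(x)\le d(x,F)$ for all $x$, and $u(x)=o(d(x,F))$ uniformly as
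$d(x,F)\to0$. Then $\mu_u(F)\le C(n-p)^+$.
\end{proposition}

\begin{proof}
Fix $\kappa$, $\delta$, and $\tau$ as in Lemma \ref{lemMass}. Choose $\rho\in(0,1/4)$ so
that $u(x)\le\delta\,d(x,F)$ whenever $d(x,F)\le4\rho$. Fix also a smooth function
$\zeta$ with compact support in $\{d(x,F)<\rho/2\}$ such that $0\le\zeta\le1$ and
$\zeta=1$ on $F$.

For $0<t<1$, let $\Psi$ be the convolution of the convex function
\[
\Psi_*(r)=\max\{0,\ \delta r-t,\ 100(r-2\rho)\},\quad r\in\R,
\]
with a nonnegative even mollifier. Then $\Psi\ge\Psi_*$ and $\Psi'\le100$. In particular,
$\Psi(r)\ge50r$ for $r\ge4\rho$. If the support of the mollifier is small enough, then
$\Psi'(\rho)\le\delta$, and $\Psi$ vanishes on $(-\infty,\sigma]$ for some
$\sigma\in(0,\rho/2)$. Choose $x_1=0,x_2,\dots,x_m$ in $F$ so that the balls
$B^n(x_j,\sigma)$ cover $F$. Let $v$ and $f$ be the functions given by \ref{obst} and
Lemma \ref{lemObs}. Then $v=0$ in a neighborhood of $F$, and the support of $\zeta$ is
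contained in the set $U$ of Lemma \ref{lemMass}.

For $s=\pm t$, define $g_s=\max\{u+s,w\}$ in $B^n(0,3)$ and $g_s=w$ in the rest of $D$.
Since $u+s<4$, we have $g_s=w$ for $|x|\ge5/2$. Thus $g_s$ is a subsolution in $D$ by
Lemma \ref{lemMax}. Next, let $x\in B^n(0,3)$ and $r=|x-x_j|$. If $r\le4\rho$, then
$u(x)-t\le\delta r-t\le\Psi(r)$, and otherwise $u(x)\le r\le\Psi(r)$. Also
$u\le3\le\psi_0$. Hence $g_{-t}\in\mathcal K$, and $g_{-t}\le v$ by Lemma
\ref{lemObs}(1).

Consider the subsolution $g=\max\{g_t,v\}$. Near $F$ we have $w=v=0$ and $g=u+t$, so
$\mu_g(F)=\mu_u(F)$. The difference $g-v$ has compact support in $D$ and satisfies
$0\le g-v\le2t$. Since $g$ is a subsolution, \eqref{mono} and Lemma \ref{lemObs}(2) give
\begin{align*}
\int_D|\nabla g-\nabla v|^p\,dx
&\le C\int_D\langle A(\nabla g)-A(\nabla v),\nabla(g-v)\rangle\,dx\\
&\le C\int_D(g-v)f\,dx\le Ct .
\end{align*}
As $\|\nabla v\|_{L^p(D)}\le C$, it follows from \eqref{mono} and H\"older's inequality
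that the $L^1(D)$ norm of $A(\nabla g)-A(\nabla v)$ is at most $Ct^{1/p}$. By Lemma
\ref{lemMass},
\[
\mu_u(F)\le\int\zeta\,d\mu_g\le\int\zeta f\,dx+Ct^{1/p}\|\nabla\zeta\|_\infty
\le\frac{C\kappa}{1-\tau^\kappa}+Ct^{1/p}\|\nabla\zeta\|_\infty .
\]
The function $\zeta$ does not depend on $t$. Letting first $t\to0$ and then $\delta\to0$,
we obtain $\mu_u(F)\le C\kappa$ for every $\kappa$ satisfying \eqref{kappa}. If $p<n$, we
take $\kappa=(n-p)/(p(n-1))$. If $p\ge n$, we let $\kappa\to0$.
\end{proof}

\begin{nonsec}{\bf Proof of Theorem \ref{thmDens}.}
The set $E_\lambda$ is a Borel set. By Egorov's theorem and inner regularity, it is
enough to estimate $\mu_u(F)$ for nonempty compact sets $F\subset E_\lambda$ on which
$s^{1-n}\mu_u(B^n(x,s))\to0$ uniformly as $s\to0$. Fix $z\in F$ and put
\[
c=C_0\lambda^{1/(p-1)},\qquad\tilde u(y)=\frac{u(z+2ry)}{2rc},\qquad
\tilde F=\frac{F-z}{2r}\subset\Bbn(0,1).
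\]
Lemma \ref{lemGrowth}, applied with radius $16r$ at the points of $F$, shows that
$\tilde u(y)\le|y-x|$ for $x\in\tilde F$ and $|y-x|\le4$. Thus
$\tilde u\le d(\cdot,\tilde F)$ in $B^n(0,3)$. The same lemma with small radii and the
uniform convergence on $F$ show that $\tilde u(y)=o(d(y,\tilde F))$ uniformly. By
\eqref{scale} and Proposition \ref{propFlat},
\[
\mu_u(F)=c^{p-1}(2r)^{n-1}\mu_{\tilde u}(\tilde F)\le C(n-p)^+\lambda r^{n-1},
\]
as required. \hfill$\square$
\end{nonsec}

\begin{nonsec}{\bf Proof of Theorem \ref{thmMain}.}
Every point $x\in Z(u)$ with $s^{1-n}\mu_u(B^n(x,s))\to0$ belongs to one of the sets
$E_\lambda$ of Theorem \ref{thmDens}, with $\lambda=1$ and with rational $x_0$ and $r$.
Since $p\ge n$, each of these countably many sets has measure zero. This proves the first
claim, and the second follows from Lemma \ref{lemCover}. \hfill$\square$
\end{nonsec}

\begin{nonsec}{\bf Proof of Theorem \ref{thmCond}.}
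We use the following standard facts about the potential \cite[Chapters 4, 8, 10]{HKM}.
The function $P$ is a supersolution of the $n$-Laplace equation with $0\le P\le1$, and
its lower semicontinuous regularization equals $1$ on $E$ outside a set of capacity zero.
Hence $u=1-P$ is a nonnegative subsolution, $\mu_u$ is the equilibrium measure, and
$E\setminus Z(u)$ has capacity zero. The measure $\mu_u$ is a bounded functional on
$W^{1,n}_0(G)$, so it vanishes on sets of capacity zero. It is therefore concentrated on
$Z(u)$, and Theorem \ref{thmMain} applies. \hfill$\square$
\end{nonsec}

\begin{remark}
The results remain true if $\nabla\Phi$ is only locally Lipschitz and \eqref{ell} holds
almost everywhere. Indeed, continuity of $D^2\Phi$ was needed only to obtain Lemma
\ref{lemMass}. Averaging $\Phi$ over rotations, with a smooth approximate identity on
$SO(n)$, gives integrands $\Phi_i$ which are smooth off the origin, satisfy \eqref{ell},
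and obey $|\nabla\Phi_i(\xi)-A(\xi)|\le\varepsilon_i|\xi|^{p-1}$ with
$\varepsilon_i\to0$. By \eqref{VI} and \eqref{mono}, the corresponding minimizers
converge to $v$ in $W^{1,p}(D)$. Their Riesz measures converge weakly, and the bound on
the open set $U$ passes to the limit.
\end{remark}

\section{Hausdorff dimension below the conformal exponent}

For $p<n$, Theorem \ref{thmDens} allows the $(n-1)$-dimensional density to vanish on a
set of positive measure. It still limits the rate of decay, because the mean loss at each
dyadic scale is at most a constant times $n-p$. In this section $2\le p<n$, so the
constants depend only on $n$ and $\Lambda$. For a nonnegative subsolution $u$ in $G$,
write $\mu=\mu_u$ and
\[
M_k(x)=\sup_{0<s\le2^{-k}}\frac{\mu(B^n(x,s))}{s^{n-1}},\qquad 2^{-k}<d(x,\partial G).
\]
This function is lower semicontinuous, and it is positive on the support of $\mu$.

\begin{lemma}\label{lemStep}
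Let $F\subset Z(u)\cap\operatorname{supp}\mu$ be a compact set with $\mu(F)>0$ on which
$M_k\to0$ uniformly. Then, for all sufficiently large $k$,
\[
\int_F\log\frac{M_k}{M_{k+1}}\,d\mu\le C_1(n-p)\mu(F),\qquad C_1=C_1(n,\Lambda).
\]
\end{lemma}

\begin{proof}
Let $r=2^{-k-5}$ and let $\{z_i\}$ be a maximal subset of $F$ whose points have mutual
distances at least $r$. The balls $B_i=B^n(z_i,r)$ cover $F$, and the overlap of the
balls $B_i^*=B^n(z_i,64r)$ is bounded in terms of $n$. For large $k$, the union of the
balls $B_i^*$ lies in $G$ and has measure at most $2\mu(F)$.

Put $\lambda_i=(16r)^{1-n}\mu(B_i^*)$. If $x\in B_i$ and $16r<s\le32r$, then
$s^{1-n}\mu(B^n(x,s))\le\lambda_i$. Hence $M_k\le\max\{M_{k+1},\lambda_i\}$ in $B_i$. By
Fubini's theorem and Theorem \ref{thmDens},
\begin{align*}
\int_{F\cap B_i}\log\frac{M_k}{M_{k+1}}\,d\mu
&\le\int_0^{\lambda_i}\mu(\{x\in F\cap B_i:M_{k+1}(x)\le\lambda\})\,\frac{d\lambda}\lambda\\
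&\le C(n-p)\lambda_ir^{n-1}\le C(n-p)\mu(B_i^*).
\end{align*}
Summing over $i$ completes the proof.
\end{proof}

\begin{nonsec}{\bf Proof of Theorem \ref{thmBelow}.}
Let $\beta=2C_1(n-p)/\log2$. By Lemma \ref{lemCover}, it is enough to show that the
points $x\in Z(u)$ with $\mu(B^n(x,s))=o(s^{n-1+\beta})$ form a set of measure zero.
Suppose that this is false. Then there are an integer $k_0$ and a compact set
$F\subset Z(u)\cap\operatorname{supp}\mu$ with $\mu(F)>0$ such that
\[
M_k\le2^{-k\beta}\quad\text{on }F,\quad k\ge k_0 .
\]
Increasing $k_0$, we may assume that Lemma \ref{lemStep} holds for all $k\ge k_0$. By
lower semicontinuity, $M_{k_0}$ has a positive minimum $c$ on $F$. Summing the
inequalities of Lemma \ref{lemStep}, we obtain for $k>k_0$
\[
(\log c+k\beta\log2)\,\mu(F)\le\int_F\log\frac{M_{k_0}}{M_k}\,d\mu
\le(k-k_0)\,C_1(n-p)\,\mu(F).
\]
Dividing by $k$ and letting $k\to\infty$ gives $\beta\log2\le C_1(n-p)$, which
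contradicts the choice of $\beta$. Thus the theorem holds with $C_*=2C_1/\log2$.
\hfill$\square$
\end{nonsec}

\end{document}
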